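\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hess}{\nabla^2}
\newcommand{\sca}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{A covariance form of the reverse log-Sobolev inequality\\ and dimension-free stability.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every log-concave probability measure $d\mu=e^{-\psi}dx$ on $\R^n$ satisfies
$\int\log\det\Hess\psi\,d\mu\le-\log\det\Cov(\mu)$, with equality only for Gaussian measures.
Equivalently, the deficit in the reverse log-Sobolev inequality is at least twice the relative entropy of $\mu$ with respect to the closest Gaussian. The factor $2$ is optimal in every dimension.
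We also obtain dimension-free stability estimates for the Blaschke-Santal\'o and $L_p$-affine isoperimetric inequalities, for log-concave functions and for convex bodies, without symmetry assumptions.
\end{abstract}

\section{Introduction.}

Let $\mu$ be a log-concave probability measure on $\R^n$ with density $e^{-\psi}$, let $S(\mu)=\int\psi\,d\mu$ be its Shannon entropy, and let $\gamma_n$ be the standard Gaussian measure. The reverse log-Sobolev inequality states that
\begin{equation}\label{rls}
\int_{\R^n}\log\det(\Hess\psi)\,d\mu\le 2\big(S(\gamma_n)-S(\mu)\big).
\end{equation}
It was found by Artstein-Avidan, Klartag, Sch\"utt and Werner \cite{AKSW}. Caglar, Fradelizi, Gu\'edon, Lehec, Sch\"utt and Werner \cite[Theorem 1]{CFGLSW} proved it without smoothness assumptions and showed that only Gaussian measures give equality.

To measure how far $\mu$ is from these extremals, let $\gamma_\mu$ be the Gaussian measure with the same mean and covariance as $\mu$, and put
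\[
D(\mu)=H(\mu\mid\gamma_\mu)=S(\gamma_n)+\tfrac12\log\det\Cov(\mu)-S(\mu).
\]
This quantity is affine invariant. It is the least relative entropy of $\mu$ with respect to a Gaussian measure, and it vanishes only when $\mu$ is Gaussian. Our main result replaces the entropy in \eqref{rls} by the covariance.

\begin{theo}\label{main}
Let $\mu$ be a log-concave probability measure on $\R^n$ with density $e^{-\psi}$. Then
\begin{equation}\label{mainineq}
\int_{\R^n}\log\det(\Hess\psi)\,d\mu\ \le\ -\log\det\Cov(\mu)\ =\ 2\big(S(\gamma_n)-S(\mu)\big)-2D(\mu).
\end{equation}
Equality holds if and only if $\mu$ is Gaussian. In no dimension can the factor $2$ in front of $D(\mu)$ be replaced by a larger one.
\end{theo}

The earlier stability estimate for \eqref{rls} is due to Caglar and Werner \cite{CW} and rests on the work of Barthe, B\"or\"oczky and Fradelizi \cite{BBF}. When the deficit is $\varepsilon$, it bounds a local $L^1$ distance from $\psi$ to a quadratic function by $C_n\varepsilon^{1/(129n^2)}$. Theorem \ref{main} gives $D(\mu)\le\varepsilon/2$. By Pinsker's inequality, the densities of $\mu$ and $\gamma_\mu$ are then at $L^1$ distance at most $\sqrt\varepsilon$.

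One may also compare \eqref{mainineq} with the Brascamp-Lieb inequality \cite{BL}. Applied to linear functions, the latter yields $\log\det\Cov(\mu)\le\log\det\int(\Hess\psi)^{-1}d\mu$. Theorem \ref{main} says that the concave function $\log\det$ may be moved inside the integral.

In \cite{CFGLSW}, inequality \eqref{rls} and the functional $L_p$-affine isoperimetric inequalities are derived from the functional Blaschke-Santal\'o inequality \cite{Ball,AKM,Lehec}. Our method also gives a dimension-free remainder in that inequality.

\begin{theo}\label{santalo}
Let $\psi:\R^n\to\R\cup\{+\infty\}$ be convex with $0<\int e^{-\psi}<\infty$, and let $\mu$ be the probability measure with density proportional to $e^{-\psi}$. If $\int xe^{-\psi(x)}dx=0$ or $\int xe^{-\psi^*(x)}dx=0$, then
\[
\int_{\R^n}e^{-\psi}\,dx\int_{\R^n}e^{-\psi^*}\,dx\le(2\pi)^n\,e^{-D(\mu)/12}.
\]
\end{theo}

The order in $D(\mu)$ is optimal. We do not determine the best constant here, but we show that it is smaller than $1$. For a convex body $K$ with centroid at $0$, Theorem \ref{santalo} gives
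\[
|K|\,|K^\circ|\le|B_2^n|^2\,e^{-A(K)^2/48},
\]
where $A(K)$ is the relative volume of the symmetric difference with the closest ellipsoid. The exponent $2$ was obtained recently by B\"or\"oczky, Patsalos and Saroglou \cite{BPS}, for symmetric bodies and with a constant depending on $n$. For general bodies, an estimate in the Banach-Mazur distance is due to Ball and B\"or\"oczky \cite{BB}.

The proofs use the Brenier map from $\gamma_n$ to $\mu$ and the twice differentiated Monge-Amp\`ere equation, a tool developed in \cite{Caf,Kol,KK}. Chen and Klartag \cite{CK} combined this equation, for moment maps, with the symmetry of third derivatives and a Poincar\'e inequality. The closest works in method are the proof of the sharp bound $S(\mu)\ge n+\frac12\log\det\Cov(\mu)$ by OpenAI \cite{OAI} and the proof of the slicing theorem by Kipp and Milman \cite{KM}. Both use Gaussian transport in an adapted affine position. The identity of Lemma \ref{identity}, the rearrangement step in Lemma \ref{reverse} and the resolvent formula \eqref{R1} appear in \cite{OAI}. There the term containing $\Hess\psi$ is discarded, being non-negative. For Theorem \ref{main} we keep this term and estimate it, with a multiplier chosen so that nothing is lost to second order at the Gaussian.

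Section \ref{sec:transport} collects the transport tools and Section \ref{sec:main} proves Theorem \ref{main}. Section \ref{sec:stab} contains Theorem \ref{santalo} and the applications to $L_p$-affine surface areas.

\subsection{Notations}

For a convex function $\psi$, we write $\Omega_\psi$ for the interior of its domain and $\psi^*$ for its Legendre transform. The Hessian $\Hess\psi$ is taken in the sense of Alexandrov, and $X_\psi\subset\Omega_\psi$ is the set where it exists and is invertible. The left side of \eqref{mainineq} may equal $-\infty$.

The symbol $\E$ denotes integration against $\gamma_n$, and $\|\cdot\|$ is the Hilbert-Schmidt norm. For a matrix field $M$ we put $\|\nabla M\|^2=\sum_k\|\partial_kM\|^2$. If $M,N$ are symmetric fields and $\E N=0$, the Gaussian Poincar\'e inequality, applied to the entries of $M$, gives
\begin{equation}\label{poinc}
\E\tr(MN)\le\big(\E\|\nabla M\|^2\big)^{1/2}\big(\E\|N\|^2\big)^{1/2}\le\tfrac12\E\|\nabla M\|^2+\tfrac12\E\|N\|^2 .
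\end{equation}

For $h\in C^1(0,\infty)$, let $h[s,t]=\frac{h(s)-h(t)}{s-t}$ and $h[t,t]=h'(t)$. Let $M$ be a $C^1$ field of positive definite matrices which, at a given point, is diagonal with eigenvalues $t_i$. The Daleckii-Krein formula \cite[Section V.3]{Bhatia} says that at this point
\begin{equation}\label{DK}
(\partial_kh(M))_{ij}=h[t_i,t_j]\,(\partial_kM)_{ij}.
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{mean}
h[s,t]^2\le\text{ the mean of }(h')^2\text{ between $s$ and $t$}.
\end{equation}
Finally, we set $\chi(t)=t-1-\log t$.

\section{Transport from the Gaussian measure.}\label{sec:transport}

\subsection{Regular measures.}

We call a probability measure $e^{-\psi}dx$ \emph{regular} if $\psi\in C^\infty(\R^n)$ and $c_1\Id\le\Hess\psi\le c_2\Id$ for some $c_1,c_2>0$.

\begin{lem}\label{approx}
Let $d\mu=e^{-\psi}dx$ be a log-concave probability measure. Then $\log_+\det\Hess\psi\in L^1(\mu)$. Moreover, there are regular measures $d\mu_j=e^{-\psi_j}dx$ such that $\int(1+|x|^2)|e^{-\psi_j}-e^{-\psi}|\,dx\to0$, $S(\mu_j)\to S(\mu)$ and
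\[
\liminf_j\int\log\det(\Hess\psi_j)\,d\mu_j\ge\int\log\det(\Hess\psi)\,d\mu .
\]
\end{lem}

\begin{proof}
We may assume that $\psi$ is lower semi-continuous. There are $a,b>0$ with $\psi\ge a|x|-b$. Hence $\psi\in L^1(\mu)$. Also $|\nabla\psi|\in L^1(\mu)$, because the variation of $e^{-\psi}$ on a line is at most twice its supremum there.

Put $F(y)=(1+|y|)^{-n-1}$. McCann's change of variable formula \cite{McCann} gives $\int_{\Omega_\psi}F(\nabla\psi)\det\Hess\psi\,dx\le\int F\,dy<\infty$. The first claim follows from $\log_+s\le st+|\log t|$ with $s=\det\Hess\psi$ and $t=F(\nabla\psi)e^\psi$.

For $k\ge a$ let $u_k(x)=\inf_z(\psi(z)+k|x-z|)$. These functions are convex and $k$-Lipschitz, they are bounded below by $a|x|-b$, and they increase to $\psi$. On any compact subset of $\Omega_\psi$ they equal $\psi$ for large $k$. Let $\zeta_k$ be a standard even mollifier of radius $k^{-2}$, and for $\eta>0$ put
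\[
\psi_{k,\eta}=u_k*\zeta_k+\eta|x|^2/2 .
\]
The Hessian of $\psi_{k,\eta}$ is bounded and is at least $\eta\,\Id$. Also $u_k\le u_k*\zeta_k\le u_k+1/k$. By dominated convergence, the densities converge in the weighted $L^1$ norm, and the entropies converge, when $k\to\infty$ and then $\eta\to0$.

The distributional Hessian of $\psi$ on $\Omega_\psi$ is a positive matrix measure with absolutely continuous part $\Hess\psi\,dx$. So for almost every $x\in\Omega_\psi$ and large $k$,
\[
\Hess(u_k*\zeta_k)(x)\ge(\Hess\psi*\zeta_k)(x)\longrightarrow\Hess\psi(x).
\]
Since $\log\det\Hess\psi_{k,\eta}\ge n\log\eta$, Fatou's lemma gives
\[
\liminf_k\int\log\det(\Hess\psi_{k,\eta})\,e^{-\psi_{k,\eta}}dx\ge\int\log\det(\Hess\psi)\,e^{-\eta|x|^2/2}\,d\mu .
\]
As $\eta\to0$, the right side tends to $\int\log\det(\Hess\psi)\,d\mu$, by monotone convergence of the positive and negative parts. It remains to take a diagonal sequence and normalize.
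\end{proof}

Let $\mu$ be regular. By Brenier's theorem \cite{Brenier}, the optimal coupling of $\gamma_n$ and $\mu$ for the quadratic cost is unique and is given by the gradient of a convex function $\varphi$. We write
\[
\Theta=\Hess\varphi,\qquad V=(\Hess\psi)\circ\nabla\varphi .
\]
The function $\varphi$ is smooth \cite{CEF}. Caffarelli's contraction theorem \cite{Caf}, applied to $\nabla\varphi$ and to its inverse, gives $c_2^{-1/2}\Id\le\Theta\le c_1^{-1/2}\Id$. The Monge-Amp\`ere equation reads
\begin{equation}\label{MA}
\log\det\Theta(y)=\psi(\nabla\varphi(y))-\tfrac12|y|^2-\tfrac n2\log(2\pi).
\end{equation}
Integrating it, we get
\begin{equation}\label{entropy}
S(\mu)=S(\gamma_n)+\E\log\det\Theta .
\end{equation}
We say that $\mu$ is \emph{normalized} if it is regular, centered and $\E\Theta=\Id$ (compare \cite{KM}).

\begin{lem}\label{position}
Every centered regular measure has a normalized linear image. If $\mu$ is normalized and
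\[
v=\E\|\Theta-\Id\|^2,\qquad w=-\E\log\det\Theta=\E\tr\chi(\Theta),
\]
then
\begin{equation}\label{covbound}
\log\det\Cov(\mu)\le v/2\qquad\text{and}\qquad D(\mu)\le v/4+w.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of matrices $\int x\otimes y\,d\pi(x,y)$, where $\pi$ is a coupling of $\mu$ and $\gamma_n$. It is compact and convex. It contains $\E[\nabla\varphi(y)\otimes y]=\E\Theta$, which has positive determinant. Let $M$ maximize the determinant on $\mathcal C$, and replace $\mu$ by its image under $M^{-1}$. Then $\Id$ maximizes the determinant on the new set $\mathcal C$. Differentiating along segments gives $\tr N\le n$ for all $N\in\mathcal C$. The coupling which produces $\Id$ is therefore optimal. So it is the Brenier coupling, and $\E\Theta=\Id$.

If $\mu$ is normalized, the Hermite expansion of $\nabla\varphi(y)-y$ has no term of degree $0$ or $1$. Hence
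\[
\log\det\Cov(\mu)\le\tr\Cov(\mu)-n=\E|\nabla\varphi(y)-y|^2\le v/2 .
\]
The bound on $D(\mu)$ follows from \eqref{entropy}.
\end{proof}

\subsection{An integral identity.}

In sums over $i,j,k$ below, $t_i$ are the eigenvalues of $\Theta$ at the point considered, and $\varphi_{ijk}$ are the third derivatives of $\varphi$ in an orthonormal eigenbasis at that point. Since $\varphi_{ijk}$ is symmetric, the coefficient of $\varphi_{ijk}^2$ may always be averaged over permutations of the indices.

\begin{lem}\label{identity}
Let $\mu$ be regular. Then $\E\|\nabla\Theta\|^2<\infty$, and for every $h\in C^1(0,\infty)$,
\begin{equation}\label{id}
\E\tr\big(h(\Theta)\,\Theta V\Theta\big)=\E\tr h(\Theta)-\E\sum_{i,j,k}\varphi_{ijk}^2\left(\frac{h[t_i,t_j]}{t_k}+\frac{h(t_k)}{t_it_j}\right).
\end{equation}
\end{lem}

\begin{proof}
Let $Lu=\tr(\Theta^{-1}\Hess u)-\sca{\nabla\psi(\nabla\varphi),\nabla u}$. By the symmetry of third derivatives and \eqref{MA},
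\[
\operatorname{div}\Theta^{-1}=-\Theta^{-1}\nabla\log\det\Theta=\Theta^{-1}y-\nabla\psi(\nabla\varphi).
\]
Therefore $\E[u_1Lu_2]=-\E\sca{\Theta^{-1}\nabla u_1,\nabla u_2}$ whenever $u_1$ has compact support. Differentiating \eqref{MA} twice gives
\begin{equation}\label{twice}
\Theta V\Theta=\Id+L\Theta-Q,\qquad Q_{kl}=\tr(\Theta^{-1}\partial_k\Theta\,\Theta^{-1}\partial_l\Theta).
\end{equation}
Let $0\le\xi_R\le1$ be a compactly supported cutoff, equal to $1$ on the ball of radius $R$, with $|\nabla\xi_R|\le2/R$. Take the trace of \eqref{twice}, multiply by $\xi_R^2$ and integrate. Since $V\ge0$ and $\Theta^{\pm1}$ are bounded, we get, with $c,C>0$ independent of $R$,
\[
c\,\E\,\xi_R^2\|\nabla\Theta\|^2\le\E\,\xi_R^2\tr Q\le n+\frac CR\big(\E\,\xi_R^2\|\nabla\Theta\|^2\big)^{1/2}.
\]
Thus $\E\|\nabla\Theta\|^2<\infty$. Now multiply \eqref{twice} by $\xi_Rh(\Theta)$, take the trace and integrate by parts. The term containing $\nabla\xi_R$ vanishes as $R\to\infty$. By \eqref{DK}, the term $L\Theta$ produces the first fraction in \eqref{id}. The second comes from $Q_{kk}=\sum_{i,j}\varphi_{ijk}^2/(t_it_j)$.
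\end{proof}

For a field $M$ of positive definite matrices, put $\mathcal I(M)=\E\sum_k\tr\big((M^{-1}\partial_kM)^2\big)$. The choice $h=1$ in \eqref{id} shows that $\mathcal I(\Theta)\le n$.

\begin{lem}\label{logbound}
Let $M$ be a $C^1$ symmetric field with spectrum in a fixed compact subset of $(0,\infty)$ and with $\E M=\Id$. Then
\[
-\E\log\det M\le\big(\mathcal I(M)\;\E\|M-\Id\|^2\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Since $\chi(t)\le(t-1)\log t$, the left side is at most $\E\tr((M-\Id)\log M)$. By \eqref{mean}, $\log[s,t]^2\le1/(st)$. So \eqref{DK} gives $\E\|\nabla\log M\|^2\le\mathcal I(M)$, and we conclude with \eqref{poinc}.
\end{proof}

\section{Proof of the improved reverse log-Sobolev inequality.}\label{sec:main}

For $t>0$ define
\[
f(t)=\int_1^t\frac{\sqrt{1+3s^2}}{2s}\,ds,\qquad
\Phi(t)=4(t-1)f(t)-3t(t-1)+\log\frac{t^2(1+t^2)}2 .
\]

\begin{lem}\label{scalar}
The function $\Phi$ is non-negative. For every $\varepsilon>0$ there is $C_\varepsilon$ such that $(t-1)^2\le\varepsilon+C_\varepsilon\Phi(t)$ for all $t>0$.
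\end{lem}

\begin{proof}
We have $\Phi(1)=\Phi'(1)=0$. Put $r=\sqrt{1+3t^2}$, so that $f'=r/(2t)$ and $f''=-1/(2rt^2)$. Then
\begin{align*}
\frac{t^2}2\,\Phi''(t)&=2rt+\frac{1-t}r-1-3t^2+\frac{t^2(1-t^2)}{(1+t^2)^2}\\
&=\frac{1+t+6t^3}{r}-\frac{1+4t^2+8t^4+3t^6}{(1+t^2)^2}.
\end{align*}
Both fractions in the last line are positive, so we may compare their squares. Expanding gives
\[
(1+t+6t^3)^2(1+t^2)^4-(1+3t^2)(1+4t^2+8t^4+3t^6)^2=t(1-t)^2P(t),
\]
where
\begin{align*}
P(t)={}&2-2t+14t^2-4t^3+38t^4+8t^5+58t^6\\
&+31t^7+54t^8+30t^9+18t^{10}+9t^{11}.
\end{align*}
The first five terms add up to $(2-2t+t^2)+t^2(13-4t+38t^2)>0$. Hence $\Phi$ is strictly convex, with minimum $0$ at $t=1$. The last claim follows, since $\Phi(t)/t^2\to2\sqrt3-3>0$ as $t\to\infty$.
\end{proof}

\begin{prop}\label{smooth}
If $d\mu=e^{-\psi}dx$ is normalized, then
\[
\int\log\det(\Hess\psi)\,d\mu+\log\det\Cov(\mu)\le-\E\tr\Phi(\Theta).
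\]
\end{prop}

\begin{proof}
We apply Lemma \ref{identity} with $h(t)=(1+t^2)/2$. The coefficient of $\varphi_{ijk}^2$ in \eqref{id} is
\[
\frac{t_i+t_j}{2t_k}+\frac{t_k^2}{2t_it_j}+\frac1{2t_it_j}.
\]
By the arithmetic-geometric mean inequality, the averages of the first two terms over permutations are at least $1$ and $\frac12$ respectively. Since $2f'(t)^2=\frac32+\frac1{2t^2}$, inequality \eqref{mean} gives
\[
\frac32+\frac1{2t_it_j}\ge2f[t_i,t_j]^2 .
\]
By \eqref{DK}, the sum in \eqref{id} is therefore at least $2\|\nabla f(\Theta)\|^2$. Using \eqref{poinc} with $M=f(\Theta)$ and $N=\Theta-\Id$, we obtain
\begin{equation}\label{step1}
\E\tr\big(h(\Theta)\Theta V\Theta\big)\le\E\tr h(\Theta)-4\,\E\tr\big((\Theta-\Id)f(\Theta)\big)+2v .
\end{equation}
Next, $\log\det N\le\tr N-n$ for positive definite $N$. Taking $N=h(\Theta)^{1/2}\Theta V\Theta\,h(\Theta)^{1/2}$ yields
\begin{equation}\label{step2}
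\log\det V\le\tr\big(h(\Theta)\Theta V\Theta\big)-n-\log\det\big(\Theta^2h(\Theta)\big).
\end{equation}
Note that $\E\log\det V=\int\log\det(\Hess\psi)\,d\mu$. Combining \eqref{step1}, \eqref{step2} and \eqref{covbound}, we bound the left side of the proposition by $\E\tr G(\Theta)$, where
\[
G(t)=h(t)-1-4(t-1)f(t)+\tfrac52(t-1)^2-\log\big(t^2h(t)\big)=-\Phi(t)-2(t-1).
\]
Since $\E\Theta=\Id$, the linear term does not contribute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The difference between the two sides of \eqref{mainineq} is affine invariant. So Lemma \ref{position}, Proposition \ref{smooth} and Lemma \ref{scalar} prove the inequality for regular measures. Lemma \ref{approx} extends it to all log-concave measures.

Gaussian measures clearly give equality. Conversely, assume that $\mu$ gives equality, and take $\mu_j$ as in Lemma \ref{approx}. Let $\Theta_j,v_j,w_j$ correspond to a normalized affine image of $\mu_j$. Proposition \ref{smooth} forces $\E\tr\Phi(\Theta_j)\to0$, so $v_j\to0$ by Lemma \ref{scalar}. Lemma \ref{logbound} and $\mathcal I(\Theta_j)\le n$ give $w_j\le\sqrt{nv_j}$. By \eqref{covbound}, $D(\mu)=\lim D(\mu_j)=0$, and $\mu$ is Gaussian.

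For the optimality, let $\mu_a$ have density $x^{a-1}e^{-x}/\Gamma(a)$ on $(0,\infty)$, with $a>1$. Its variance is $a$ and $\psi''=(a-1)/x^2$. As $a\to\infty$, Stirling's formula gives
\[
\int\log\psi''\,d\mu_a+\log a=\log\big(a(a-1)\big)-2\frac{\Gamma'(a)}{\Gamma(a)}=O(a^{-2})
\]
and
\[
S(\mu_a)=a+\log\Gamma(a)-(a-1)\frac{\Gamma'(a)}{\Gamma(a)}=\frac12\log(2\pi ea)-\frac1{3a}+O(a^{-2}).
\]
So $D(\mu_a)=\frac1{3a}+O(a^{-2})$, and the deficit in \eqref{rls} divided by $D(\mu_a)$ tends to $2$. In dimension $n$, use $\mu_a\otimes\gamma_{n-1}$.
\end{proof}

\noindent{\bf Remark.} Theorem \ref{main} says that the geometric mean of $\det(\Cov(\mu)\Hess\psi)$ with respect to $\mu$ is at most $1$. This is false for every power mean of exponent $p>0$. Indeed, for the measures above, $\log\int(a\psi'')^p\,d\mu_a=2p^2/a+O(a^{-2})$.

\section{Stability of affine isoperimetric inequalities.}\label{sec:stab}

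\subsection{The functional Blaschke-Santal\'o inequality.}

We begin with a second use of Lemma \ref{identity}.

\begin{lem}\label{reverse}
If $\mu$ is normalized, then $v\le8w$.
\end{lem}

\begin{proof}
Let $g=h=0$ on $(0,1]$, and for $t\ge1$ let
\[
g(t)=2\chi(t),\qquad h(t)=2(t-1)^2-4\chi(t).
\]
For $t\ge1$ we have $h'(t)=4(t-1)^2/t$. Thus $h$ is $C^1$, non-negative, non-decreasing and convex, and $g'(t)^2=h'(t)/t$ everywhere.

If $t_1\le t_2\le t_3$, then $h[t_2,t_3]\ge h[t_1,t_3]\ge h[t_1,t_2]$. These numbers are ordered like $1/t_1,1/t_2,1/t_3$. By the rearrangement inequality,
\[
\sum_{i,j,k}\varphi_{ijk}^2\frac{h[t_i,t_j]}{t_k}\ge\sum_{i,j,k}\varphi_{ijk}^2\,h[t_i,t_j]\,\frac12\Big(\frac1{t_i}+\frac1{t_j}\Big).
\]
The factor $h[t_i,t_j]$ is the mean of the non-decreasing function $h'$ between $t_i$ and $t_j$. The factor $\frac12(1/t_i+1/t_j)$ is at least the mean of the decreasing convex function $1/t$. By Chebyshev's integral inequality and \eqref{mean}, their product is at least $g[t_i,t_j]^2$.

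The left side of \eqref{id} and the terms $h(t_k)/(t_it_j)$ are non-negative. Hence $\E\tr h(\Theta)\ge\E\|\nabla g(\Theta)\|^2$, and \eqref{poinc} gives
\[
\E\tr q(\Theta)\ge0,\qquad\text{where}\quad q(t)=h(t)-2(t-1)g(t)+(t-1)^2 .
\]
It now suffices to check that $(t-1)^2+2q(t)\le8\chi(t)$. For $t\le1$ this reads $3(t-1)^2\le8\chi(t)$, which follows from $\chi(t)\ge(t-1)^2/2$. For $t\ge1$ it reads
\[
\chi(t)\ge\frac{7(t-1)^2}{8(t+1)} .
\]
Both sides vanish at $1$, and the inequality between their derivatives reduces to $t^2-5t+8\ge0$.
\end{proof}

Let $T(\mu,\nu)$ be the supremum of $\int\sca{x,y}\,d\pi$ over all couplings $\pi$ of $\mu$ and $\nu$. Without its last term, the next inequality is Fathi's symmetrized Talagrand inequality \cite{Fathi}. Other coupling and transport proofs of inequalities of this type are given in \cite{CFM,CLXX}.

\begin{prop}\label{talagrand}
Let $\mu,\nu$ be probability measures with log-concave densities on $\R^n$, one of which is centered. Then
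\[
S(\mu)+S(\nu)\le n\log(2\pi)+T(\mu,\nu)-\tfrac1{12}D(\mu).
\]
\end{prop}

\begin{proof}
Translating the other measure changes none of the terms, so we may assume that both are centered. The convergence in Lemma \ref{approx} implies convergence in the quadratic Wasserstein distance, for which $T$ is continuous. After recentering the approximations, we may thus assume that both measures are regular. The inequality is unchanged if we apply a linear map $A$ to $\mu$ and $(A^t)^{-1}$ to $\nu$. So we may also assume that $\mu$ is normalized.

Let $\nabla\tilde\varphi$ be the Brenier map from $\gamma_n$ to $\nu$, and let $\tilde\Theta=\Hess\tilde\varphi$. With $(P_s)$ the Ornstein-Uhlenbeck semigroup, put
\[
M=\int_0^\infty e^{-s}P_s\Theta\,ds .
\]
This field is $C^1$ with bounded derivatives. It obeys the same spectral bounds as $\Theta$, and $\E M=\Id$. It is obtained from $\Theta$ by dividing the Hermite component of degree $d$ by $d+1$. Expanding in Hermite polynomials therefore gives
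\begin{align}
\E\sca{\nabla\varphi,\nabla\tilde\varphi}&=\E\tr(M\tilde\Theta),\label{R1}\\
\E\|M-\Id\|^2&\le v/4,\label{R2}\\
\E\tr\big(N(\Theta-M)\big)&=\E\sum_k\tr(\partial_kN\,\partial_kM)\quad\text{for }N\in W^{1,2}(\gamma_n).\label{R3}
\end{align}
By \eqref{R1} and the trace-determinant inequality,
\[
T(\mu,\nu)\ge\E\tr(M\tilde\Theta)\ge n+\E\log\det M+\E\log\det\tilde\Theta .
\]
Put $\delta=\E\log\det M-\E\log\det\Theta$. Applying \eqref{entropy} to both measures, we get
\[
S(\mu)+S(\nu)\le n\log(2\pi)+T(\mu,\nu)-\delta .
\]
It remains to show that $D(\mu)\le12\delta$. The trace-determinant inequality and \eqref{R3} with $N=M^{-1}$ give
\[
\delta\ge n-\E\tr(M^{-1}\Theta)=\mathcal I(M).
\]
By Lemma \ref{logbound}, \eqref{R2} and Lemma \ref{reverse},
\[
w-\delta=-\E\log\det M\le\sqrt{\delta v/4}\le\sqrt{2\delta w}\le\delta+w/2 .
\]
Hence $w\le4\delta$, and \eqref{covbound} yields $D(\mu)\le v/4+w\le3w\le12\delta$.
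\end{proof}

\begin{proof}[Proof of Theorem \ref{santalo}]
Since $e^{-\psi}$ is integrable, $\psi^*$ is finite near $0$, so $\int e^{-\psi^*}>0$. This integral is finite. In the second case this follows from the hypothesis, and in the first case from $0\in\Omega_\psi$. Let $\nu$ be the probability measure with density proportional to $e^{-\psi^*}$. Then
\[
\log\int e^{-\psi}+\log\int e^{-\psi^*}=S(\mu)+S(\nu)-\int\psi\,d\mu-\int\psi^*\,d\nu .
\]
Since $\psi(x)+\psi^*(y)\ge\sca{x,y}$, the right side is at most $S(\mu)+S(\nu)-T(\mu,\nu)$. We conclude with Proposition \ref{talagrand}.
\end{proof}

\noindent{\bf Remark.} The constant $\frac1{12}$ cannot be replaced by $1$. Let $\psi_0(x)=x\log(x/m)-x$ on $(0,\infty)$ and $Z=\int e^{-\psi_0}$. Let $a$ and $\sigma^2$ be the mean and variance of the density $e^{-\psi_0}/Z$. As $m\to\infty$, Laplace's method gives, up to $O(m^{-3})$,
\[
\log Z=m+\tfrac12\log(2\pi m)-\tfrac1{24m}-\tfrac1{48m^2},\qquad a=m+\tfrac12+\tfrac1{24m}+\tfrac1{24m^2},
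\]
and also $\log\sigma^2=\log m-\frac1{24m^2}$. For the centered function $\psi=\psi_0(\cdot+a)$ one has $S(\mu)=\log Z+1-a$ and $\int e^{-\psi^*}=\Gamma(a)m^{-a}$. Hence, again up to $O(m^{-3})$,
\[
\log\frac{2\pi}{\int e^{-\psi}\int e^{-\psi^*}}=\frac1{12m}+\frac1{48m^2},\qquad D(\mu)=\frac1{12m}+\frac1{24m^2}.
\]
This example also shows that the linear dependence on $D(\mu)$ is the right one.

\subsection{The functional $L_p$-affine surface area.}

The $L_\lambda$-affine surface area of $\psi$ is defined in \cite{CFGLSW} by
\[
as_\lambda(\psi)=\int_{X_\psi}e^{(2\lambda-1)\psi(x)-\lambda\sca{x,\nabla\psi(x)}}\big(\det\Hess\psi(x)\big)^\lambda\,dx .
\]

\begin{cor}\label{asl}
Under the assumptions of Theorem \ref{santalo}, for every $\lambda\in[0,1]$,
\[
as_\lambda(\psi)\le(2\pi)^{n\lambda}\,e^{-\lambda D(\mu)/12}\Big(\int e^{-\psi}\Big)^{1-2\lambda}.
\]
If $X_\psi$ has full measure in $\Omega_\psi$, the reverse inequality holds for every $\lambda<0$.
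\end{cor}

\begin{proof}
By \cite[Corollary 1]{CFGLSW}, $as_\lambda(\psi)\le(\int_{X_\psi}e^{-\psi})^{1-\lambda}(\int_{X_{\psi^*}}e^{-\psi^*})^\lambda$ for $\lambda\in[0,1]$, and the opposite inequality holds for $\lambda<0$. Now apply Theorem \ref{santalo}.
\end{proof}

\subsection{The case of convex bodies.}

Let $K\subset\R^n$, $n\ge2$, be a convex body with centroid at $0$. Let $\Cov(K)$ be the covariance of the uniform measure on $K$, and let $L_K=(\det\Cov(K)/|K|^2)^{1/(2n)}$ be its isotropic constant. Put $A(K)=\inf|K\triangle\mathcal E|/|K|$, the infimum being over centered ellipsoids with $|\mathcal E|=|K|$. We write $\kappa_K$, $N_K$ and $\sigma_K$ for the Gauss curvature, the outer unit normal and the normalized cone measure on $\partial K$, and $as_p(K)$ for the $L_p$-affine surface area.

\begin{cor}\label{bodies}
Let $D_K=n\log(L_K/L_{B_2^n})$. Then $D_K\ge A(K)^2/4$, and for every $p\ge0$,
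\begin{align*}
\int_{\partial K}\log\frac{\kappa_K(x)}{\sca{x,N_K(x)}^{n+1}}\,d\sigma_K(x)&\le2\log\frac{|B_2^n|}{|K|}-2D_K,\\
|K|\,|K^\circ|&\le|B_2^n|^2\,e^{-D_K/12},\\
\frac{as_p(K)}{as_p(B_2^n)}&\le\Big(\frac{|K|}{|B_2^n|}\Big)^{\frac{n-p}{n+p}}\exp\Big(-\frac p{n+p}\cdot\frac{D_K}{12}\Big).
\end{align*}
\end{cor}

\begin{proof}
Take $\psi=\|\cdot\|_K^2/2$, where $\|\cdot\|_K$ is the gauge of $K$. Then $\psi^*=\|\cdot\|_{K^\circ}^2/2$ and $\int e^{-\psi}=(2\pi)^{n/2}|K|/|B_2^n|$. The measure $\mu$ is the law of $RU$, where $U$ is uniform in $K$ and $R$ is independent of $U$, with density proportional to $r^{n+1}e^{-r^2/2}$ on $(0,\infty)$. So $\mu$ is centered, $\Cov(\mu)=(n+2)\Cov(K)$ and $\int\psi\,d\mu=n/2$. It follows that $D(\mu)=D_K$.

By \cite[Lemma 1 and Theorem 3]{CFGLSW}, the $0$-homogeneous function $\det\Hess\psi$ equals $\kappa_K/\sca{x,N_K}^{n+1}$ on $\partial K$, and
\[
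as_{\frac p{n+p}}(\psi)=(2\pi)^{n/2}\,\frac{as_p(K)}{as_p(B_2^n)} .
\]
The three inequalities are thus special cases of Theorem \ref{main}, Theorem \ref{santalo} and Corollary \ref{asl}.

To bound $D_K$ from below, we may assume that $|K|=|B_2^n|$ and that $\Cov(K)$ is scalar. Let $\alpha=|K\setminus B_2^n|/|K|$, so that $\alpha\ge A(K)/2$, and let $q=1+2/n\in(1,2]$. The integral of $|x|^2$ does not increase when $K\cap B_2^n$ is replaced by a centered ball of the same volume. The same holds when $K\setminus B_2^n$ is replaced by a shell of the same volume adjacent to $B_2^n$. Hence
\[
\frac{L_K^2}{L_{B_2^n}^2}=\frac{\int_K|x|^2dx}{\int_{B_2^n}|x|^2dx}\ge(1-\alpha)^q+(1+\alpha)^q-1\ge1+q(q-1)\alpha^2 .
\]
Using $\log(1+s)\ge2s/(2+s)$ and $n\ge2$, we conclude that
\[
D_K\ge\frac{n(n+2)\alpha^2}{n^2+(n+2)\alpha^2}\ge\alpha^2\ge\frac{A(K)^2}4 .\qedhere
\]
\end{proof}

\end{document}
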